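\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\hel}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\title{Mixing times of Ising lattice gauge theory\\
on both sides of the deconfinement transition}
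\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Glauber dynamics for Wegner's $\Z_2$ lattice gauge theory on the three-dimensional torus of side $N$, and for its $(d-2)$-form version in every dimension $d\geq3$. Rapid mixing was known under Dobrushin's condition, and slow mixing at low temperature. We show that the change takes place exactly at the deconfinement point: the mixing time is $\Theta(\log N)$ for every $\beta<\beta_c$ and $\exp(\Theta(N))$ for every $\beta>\beta_c$. The dynamics is not monotone. We attach to the spins a percolation environment which allows them to be resampled locally wherever it is well connected, and we show that an exponentially weighted sum of local relative entropies contracts.
\end{abstract}

\section{Introduction}\label{sec:intro}

Fix $d\geq3$ and let $\T=(\Z/N\Z)^d$, with edge set $E$ and set of plaquettes (unit squares) $\cP$. We identify sets of edges or of plaquettes with vectors over $\Z_2$, so that $+$ is the symmetric difference. A \emph{spin configuration} is a set $a\subseteq\cP$. Its \emph{flux} $\partial a\subseteq E$ consists of the edges that lie in an odd number of plaquettes of $a$. For $\beta>0$, let
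$$\pi(a)~\propto~e^{-2\beta|\partial a|}.$$
When $d=3$, plaquettes and edges of $\T$ correspond to links and plaquettes of the dual torus. In the variables $\sigma=(-1)^a$ on dual links, $\pi$ has weight $\exp(\beta\sum\sigma\sigma\sigma\sigma)$, where the sum runs over dual plaquettes. This is Wegner's \emph{Ising lattice gauge theory} \cite{Weg}. For general $d$ it is the $\Z_2$ gauge theory with spins on the $(d-2)$-cells of the dual torus.

The \emph{Glauber dynamics} $(a_t)_{t\geq0}$ is defined as follows:
\begin{itemize}
\item[(i)] the plaquettes have independent Poisson clocks of rate $1$;
\item[(ii)] at a ring of $P$, the spin at $P$ is drawn from $\pi$ conditioned on all other spins.
\end{itemize}

The model is dual to the Ising model. Let $p_c=p_c(d)$ be the critical point of the FK-Ising model on $\Z^d$, and define $p$ and $\beta_c$ by
$$p~=~\frac{2}{1+e^{2\beta}},\qquad p_c~=~\frac{2}{1+e^{2\beta_c}}.$$
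The \emph{confined} phase is $\beta<\beta_c$, that is $p>p_c$, and the \emph{deconfined} phase is $\beta>\beta_c$. For $d=3$, numerically $\beta_c\approx0.761$.

\paragraph{Mixing time and main result.}
Write $\mu_a^t$ for the law of $a_t$ given $a_0=a$, and set
$$t_\mix(\kappa)~:=~\inf\Big\{t\geq0:\max_a\|\mu_a^t-\pi\|_\TV\leq\kappa\Big\},\qquad\kappa\in(0,1/2).$$
For the Ising model on a torus, the mixing time passes from logarithmic to exponential at the static critical point. Gauge theory has no local order parameter, and it is natural to ask whether its transition is seen by the dynamics in the same way. Stahl, Placke, Khemani and Li \cite{SPKL} proved exponentially slow mixing at low temperature for $d=3$. Malacan \cite{Mal} proved slow mixing at large $\beta$ in all dimensions, and logarithmic mixing at the small values of $\beta$ where Dobrushin's condition holds. We settle the question for every $\beta\neq\beta_c$.

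\begin{theorem}\label{thm:main}
Let $d\geq3$, $\beta\neq\beta_c$ and $\kappa\in(0,1/2)$. There exist $C$ and $N_0$ such that for all $N\geq N_0$,
\begin{align}
C^{-1}\log N~&\leq~t_\mix(\kappa)~\leq~C\log N&&\text{if }\beta<\beta_c,\label{eq:fast}\\
e^{N/C}~&\leq~t_\mix(\kappa)~\leq~e^{CN}&&\text{if }\beta>\beta_c.\label{eq:slow}
\end{align}
\end{theorem}

The main part is the upper bound in \eqref{eq:fast}, which we obtain in the following form.

\begin{theorem}\label{thm:rate}
Let $d\geq3$ and $\beta<\beta_c$. There exist $C,c>0$ and $N_0$ such that for $N\geq N_0$,
$$\max_a\|\mu_a^t-\pi\|_\TV~\leq~CN^{d/2}e^{-ct},\qquad0\leq t\leq N^c.$$
Moreover, the spectral gap is bounded away from zero uniformly in $N$.
\end{theorem}

\begin{remark}
At $\beta=\beta_c$ we only prove the lower bound in \eqref{eq:fast} and the upper bound in \eqref{eq:slow}, both of which hold for all $\beta$. The duality with the Ising model is essential for us, so we do not treat spins on links in dimension four or higher.
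\end{remark}

\paragraph{Discussion of the proof.}
The scheme comes from the work of Stauffer and Vavtar \cite{SV} on spin systems on dynamical percolation. They equilibrate the spins locally wherever the percolation environment is good. They then show that a count of disagreements, with slowly decaying exponential weights, contracts up to a small additive error. This one estimate gives two properties of a space-time box, both uniform in what happens outside it: the centre forgets its initial state, and agreement at the centre persists. A renormalization turns these into logarithmic mixing. We follow this plan with three changes.

First, we have to create the environment, which we do by adding independent edges to the flux. For $\beta<\beta_c$ this gives a supercritical FK-Ising configuration. Where it has a locally unique large cluster, every change of spins compatible with it is a sum of local ones (Lemma~\ref{lem:local}). On the torus this includes the changes of homology class, which are the bottleneck for $\beta>\beta_c$.

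Second, we have no useful coupling of the spins, so we replace disagreements by conditional relative entropies. The environment lets us bound the entropy in a large box by the entropies in boxes of size $\ell$, with an error $e^{-c\ell}$ per site (Proposition~\ref{prop:fact}). The direct passage from such boxes to single spins costs a factor exponential in $\ell$, which would swamp the error. An induction over scales reduces the cost to a power of $\ell$ (Lemma~\ref{lem:poincare}). The weighted sum of entropies then contracts, and we get forgetting and persistence (Lemma~\ref{lem:forget}).

Third, in place of the Peierls argument of \cite{SV} we use a doubling recursion of the kind that Martinelli and Olivieri \cite{MO} used for monotone systems.

\paragraph{Related works.}
For the Ising model, rapid mixing up to the critical point rests on monotonicity \cite{MO} or on a correlation inequality with arbitrary fields \cite{DSS}. Neither is available for the spins considered here. Blanca, Gheissari, Park and Zhang \cite{BGPZ} recently proved fast mixing for the Potts model throughout its high-temperature phase, where the random-cluster model is subcritical. They show that either the pinnings of the current law give correlation decay, or the dynamics leaves that law quickly. Proposition~\ref{prop:fact} is in a similar spirit. In our case the random-cluster model is supercritical, and pinned spins force connections in it. The use of entropy on the joint space of spins and edges is inspired by \cite{BCPSV}.

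The coupling between even subgraphs and the FK-Ising model is due to Grimmett and Janson \cite{GJ}. Hansen and Klausen \cite{HK} proved static uniqueness and mixing for the supercritical loop $O(1)$ model, which is locally the law of the flux. Their work also deals with FK measures conditioned on sources, as does Lemma~\ref{lem:env}. Our static inputs are taken from \cite{Pis,Bod,DGR,DRT}. The lower bound in \eqref{eq:slow} uses the topological bottleneck of \cite{SPKL,Mal}; what we add there is the full range of $\beta$.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
Distances are in the $\ell^\infty$ metric. Let $\Lambda_r(x)$ and $\Gamma_r(x)$ be the sets of vertices at distance at most $r$ and exactly $r$ from $x$. Let $E_r(x)$ and $\cP_r(x)$ be the edges and plaquettes with all their vertices in $\Lambda_r(x)$. We omit the centre when it is a fixed vertex $o$. We only use radii $r\leq N/4$, so boxes are copies of boxes in $\Z^d$. Call a set of edges \emph{even} if all its degrees are even. Fluxes are even, and
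\begin{equation}\label{eq:fill}
\text{every even subset of $E_r(x)$ is the flux of a subset of $\cP_r(x)$.}
\end{equation}
Constants $C,c>0$ depend only on $d$ and $\beta$, and may change from line to line. We write $\eps_\ell$ for any quantity bounded by $Ce^{-c\ell}$. Thus $\ell^C\eps_\ell$ and $\sqrt{\eps_\ell}$ are again written $\eps_\ell$.

\paragraph{Entropy and variance.}
For $A\subseteq\cP$, let $\sE_A$ be the conditional expectation under $\pi$ given the spins outside $A$. The generator is $\mathcal L=\sum_P(\sE_P-1)$. A \emph{density} is a function $f\geq0$ with $\pi[f]=1$. By reversibility, $f_t:=e^{t\mathcal L}f$ is the density at time $t$. Norms are taken under $\pi$. Put
$$\Var_Au~:=~\|u-\sE_Au\|_2^2,\qquad\Ent_Af~:=~\pi\big[f\log(f/\sE_Af)\big],\qquad\Ent f~:=~\Ent_\cP f.$$
Both quantities increase with $A$, and $\Ent_A$ is convex. Conditional probabilities of configurations on $A$ are at least $e^{-C|A|}$. Hence $\Ent_Af\leq C|A|$ for densities, and
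\begin{equation}\label{eq:entvar}
\Var_A\sqrt f~\leq~\Ent_Af~\leq~C|A|\Var_A\sqrt f;
\end{equation}
see \cite[Appendix A]{DSC} for the second inequality.

We write $D(\lambda\|\lambda')$ for relative entropy and $\hel(\lambda,\lambda')=\|\sqrt\lambda-\sqrt{\lambda'}\|_{\ell^2}$ for the Hellinger distance. The metric $\hel$ contracts under Markov kernels. We have $\hel^2\leq D$, $\hel^2\leq2\|\lambda-\lambda'\|_\TV$, and $\lambda(U)\leq2\lambda'(U)+2\hel^2$ for any event $U$. If $\lambda\leq C\lambda'$, then $D(\lambda\|\lambda')\leq C'\hel^2$ with $C'$ depending only on $C$.

\paragraph{The environment.}
Let $\rho=e^{-2\beta}$. Given $a$, form $\omega\subseteq E$ by taking $\partial a$ and adding each other edge independently with probability $\rho$. Edges of $\omega$ are called open. If $a$ has law $\mu$, we write $\tilde\mu$ for the law of $(a,\omega)$. For $\nu:=\tilde\pi$,
$$\nu(a,\omega)~\propto~\rho^{|\omega|}(1-\rho)^{|E\setminus\omega|}\mathbf 1\{\partial a\subseteq\omega\}.$$
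For $A\subseteq\cP$ define the group
$$\cG_A(\omega)~:=~\{b\subseteq A:\partial b\subseteq\omega\},\qquad\cG(\omega)~:=~\cG_\cP(\omega).$$
Under $\nu$, given $\omega$ and the spins outside $A$, the configuration $a$ is uniform on a coset of $\cG_A(\omega)$.

Let $\phi$ be the law of $\omega$ under $\nu$. Let $\phi^\xi_\Lambda$ be the FK-Ising measure on $\Lambda$ with parameter $p=2\rho/(1+\rho)$ and boundary condition $\xi$, where $\xi=0$ is free and $\xi=1$ is wired. We use the standard monotonicity properties of these measures \cite{Gri}. Under $\phi$, given all other edges, $e$ is open with probability $p$ if $e\in\partial b$ for some $b\in\cG(\omega\cup e)$, and with probability $\rho$ otherwise. By \eqref{eq:fill}, for $e$ in a box $\Lambda$ this probability lies between those for $\phi^0_\Lambda$ and $\phi_\Lambda^1$. Holley's theorem therefore gives:
\begin{itemize}
\item[(C)] Given the edges outside $\Lambda$ and those in any set $S$ inside $\Lambda$, the measure $\phi$ lies stochastically between $\phi^0_\Lambda(\cdot\,|\,\omega_S)$ and $\phi^1_\Lambda(\cdot\,|\,\omega_S)$.
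\end{itemize}

\begin{definition}[Good vertices]
A vertex $x$ is \emph{good} at scale $\ell$ if $\omega\cap E_\ell(x)$ has a cluster that touches all $2d$ faces of $\Lambda_\ell(x)$ and contains every open path in $E_\ell(x)$ of diameter at least $\ell$. We call it the \emph{main cluster} of $x$. Other vertices are \emph{bad}.
\end{definition}

A good vertex that is joined by an open path to distance $\ell$ from itself belongs to its main cluster. The main clusters of two adjacent good vertices intersect. Indeed, a crossing of one box in the direction of the common edge contains a path of diameter at least $2\ell-1$ in the other box.

We rely on the following known results for $d\geq3$.
\begin{itemize}
\item[(F1)] If $p>p_c$ and $e$ is incident to $x$, then $\phi^1_{\Lambda_\ell(x)}(e\in\omega)-\phi^0_{\Lambda_\ell(x)}(e\in\omega)\leq\eps_\ell$. This follows from the ratio weak mixing of \cite[Corollary 1.4]{DGR}, by conditioning a layer around the box to be open or closed.
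\item[(F2)] If $p>p_c$, then $\phi^\xi_{\Lambda_{2\ell}(x)}(x\text{ is bad})\leq\eps_\ell$ for every $\xi$ \cite{Pis,Bod}; see \cite[Section 3.1]{DGR}.
\item[(F3)] If $p>p_c$, there are $h\in\mathbb N$ and $\alpha>0$ with the following property. For all $n$, each vertex of the slab $[0,h-1]\times[-n,n]^{d-1}$ is connected to $0$ with probability at least $\alpha$ under the free measure on the slab \cite{Bod}; see \cite[Section 5.7]{Gri}.
\item[(F4)] If $p<p_c$, then $\phi^1_{\Lambda_\ell(x)}(x\leftrightarrow\Gamma_\ell(x))\leq\eps_\ell$ \cite[Theorem 1.2]{DRT}.
\end{itemize}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:rate}}\label{sec:proof}

Apart from the deduction of Theorem~\ref{thm:main} just below, we assume throughout this section that $\beta<\beta_c$. Our goal is the following estimate.

\begin{proposition}\label{prop:main}
There exist $C,c>0$ and $N_0$ such that $\Ent f_t\leq CN^de^{-ct}$ for all $N\geq N_0$, all densities $f$ and all $t\leq N^c$.
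\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The bound on total variation follows by Pinsker's inequality. The gap $\gamma$ satisfies $e^{-\gamma t}\leq2\max_a\|\mu_a^t-\pi\|_\TV$ for all $t$, and we take $t=N^c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem~\ref{thm:rate} gives the upper bound in \eqref{eq:fast}. The two lower bounds are Lemmas~\ref{lem:log} and \ref{lem:exp}. The upper bound in \eqref{eq:slow} is Lemma~\ref{lem:paths}.
\end{proof}

In Section~\ref{subsec:env} we use the environment to split the entropy among blocks. In Section~\ref{subsec:single} we pass from blocks to single plaquettes. Section~\ref{subsec:weights} contains the weighted estimate, and Section~\ref{subsec:renorm} the renormalization.

\subsection{Local resampling in a good environment}\label{subsec:env}

Fix a law $\mu$ with density $f$, and a scale $\ell\geq2$ with $3\ell\leq N/4$. Write $B_x:=\cP_{3\ell}(x)$. For functions $X,Y$ of $(a,\omega)$, let
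$$D(X\,|\,Y)~:=~\tilde\mu\Big[\log\frac{\tilde\mu(X\,|\,Y)}{\nu(X\,|\,Y)}\Big].$$
These quantities are nonnegative and satisfy the chain rule.

The first lemma says that if there is little entropy in $B_x$, then the environment near $x$ is close to a random-cluster measure, whatever the spins outside $B_x$ are.

\begin{lemma}\label{lem:env}
For each vertex $x$ there is a law $\hat\mu$ of $(a_{B_x^c},\omega)$ such that:
\begin{itemize}
\item[(i)] as laws of this pair, $\hel(\tilde\mu,\hat\mu)^2\leq2\Ent_{B_x}f+\eps_\ell$;
\item[(ii)] under $\hat\mu$, given $a_{B_x^c}$ and the edges outside $E_{2\ell}(x)$, the edges of $E_{2\ell}(x)$ have law $\phi^\xi_{\Lambda_{2\ell}(x)}$ for some $\xi$.
\end{itemize}
In particular, by \textup{(F2)},
\begin{equation}\label{eq:bad}
\tilde\mu(x\text{ is bad})~\leq~4\Ent_{B_x}f+\eps_\ell.
\end{equation}
\end{lemma}

\begin{proof}
All boxes in this proof are centred at $x$. Let $\mu'$ have density $\sE_{B_x}f$. Then $\hel(\tilde\mu,\tilde\mu')^2\leq\Ent_{B_x}f$, and conditionally on $a_{B_x^c}$ the law $\tilde\mu'$ agrees with $\nu$.

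Fix $a_{B_x^c}$. This determines the flux outside $E_{3\ell}$, so the environment there is independent of the rest. By \eqref{eq:fill}, as $a_{B_x}$ varies, the flux in $E_{3\ell}$ runs with equal multiplicities through all subsets of $E_{3\ell}$ having a prescribed set $\Sigma\subseteq\Gamma_{3\ell}$ of odd vertices. Let $\mathcal F$ be the increasing event that each cluster contains an even number of vertices of $\Sigma$. A configuration $\omega\subseteq E_{3\ell}$ with $k(\omega)$ clusters contains $2^{|\omega|+k(\omega)-|\Lambda_{3\ell}|}$ such subsets if $\omega\in\mathcal F$, and none otherwise. Since $2\rho/(1-\rho)=p/(1-p)$, the environment in $E_{3\ell}$ has law
$$\psi~=~\phi^0_{\Lambda_{3\ell}}(\cdot\,|\,\mathcal F).$$

Let $U$ be the event that at most one cluster of $\omega\cap(E_{3\ell}\setminus E_{2\ell})$ meets both $\Gamma_{3\ell}$ and $\Lambda_{2\ell}$. We show that $\psi(U^c)\leq\eps_\ell$. Consider the shells $\Lambda_n\setminus\Lambda_{n-h}$ with $n=3\ell,3\ell-h,\ldots$ and $n-h\geq2\ell$. By the FKG inequality, given any configuration off a shell, $\psi$ dominates the free measure on that shell. Any two vertices of a shell are linked by a chain of at most three slabs as in (F3). Hence they are connected within the shell with conditional probability at least $\alpha^6$.

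Fix $y,z\in\Gamma_{3\ell}$ and reveal $E_{3\ell}\setminus E_n$ for the successive values of $n$. Suppose that at some stage $y$ and $z$ are both joined to $\Gamma_n$ by revealed open edges. Then they become joined to each other at the next stage with conditional probability at least $\alpha^6$. Summing over $y$ and $z$ gives
$$\psi(U^c)~\leq~|\Gamma_{3\ell}|^2(1-\alpha^6)^{\lfloor\ell/h\rfloor}~\leq~\eps_\ell.$$

On $U$, the edges of $E_{2\ell}$ cannot merge two clusters that meet $\Sigma$, so they do not affect $\mathcal F$. Their conditional law is therefore of the form $\phi^\xi_{\Lambda_{2\ell}}$. To obtain $\hat\mu$ from $\tilde\mu'$, resample these edges from $\phi^0_{\Lambda_{2\ell}}$ on the event $U^c$. This changes the law by at most $\eps_\ell$ in total variation, which proves (i).
\end{proof}

Next we reveal one edge of the environment. The set $S$ below is arbitrary. We do not need correlation decay under all pinnings of $S$, because monotonicity gives it on average.

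\begin{lemma}\label{lem:edge}
Let $e$ be incident to $x$, let $S\subseteq E\setminus\{e\}$, and let $Y$ be a function of $a_{B_x^c}$. Then
$$\tilde\mu\Big[\log\frac{\tilde\mu(\omega_e\,|\,Y,\omega_S)}{\phi(\omega_e\,|\,\omega_S)}\Big]~\leq~C\Ent_{B_x}f+\eps_\ell.$$
\end{lemma}

\begin{proof}
For a law $\lambda$, let $\lambda^\circ$ be the law of $(Y,\omega_S,\omega_e)$. Let $\lambda^\bullet$ be obtained from $\lambda^\circ$ by redrawing $\omega_e$ from $\phi(\cdot\,|\,\omega_S)$. The left side is $D(\tilde\mu^\circ\|\tilde\mu^\bullet)$. As $\phi(e\in\omega\,|\,\omega_S)\in[\rho,p]$, it is at most $C\hel(\tilde\mu^\circ,\tilde\mu^\bullet)^2$. With $\hat\mu$ from Lemma~\ref{lem:env},
$$\hel(\tilde\mu^\circ,\tilde\mu^\bullet)~\leq~2\hel(\tilde\mu,\hat\mu)+\hel(\hat\mu^\circ,\hat\mu^\bullet),$$
so it remains to bound the last term.

Let $\Lambda=\Lambda_{2\ell}(x)$, and for $i=0,1$ let $g^i=\phi^i_\Lambda(e\in\omega\,|\,\omega_{S\cap E_{2\ell}(x)})$. These are increasing functions of $\omega$. By Lemma~\ref{lem:env}(ii) and (C), both $\hat\mu(e\in\omega\,|\,Y,\omega_S)$ and $\phi(e\in\omega\,|\,\omega_S)$ lie in $[g^0,g^1]$. The marginal of $\hat\mu$ on $E_{2\ell}(x)$ lies between $\phi^0_\Lambda$ and $\phi^1_\Lambda$. Therefore, by (F1),
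\[
\|\hat\mu^\circ-\hat\mu^\bullet\|_\TV~\leq~\hat\mu[g^1-g^0]~\leq~\phi^1_\Lambda[g^1]-\phi^0_\Lambda[g^0]~=~\phi^1_\Lambda(e\in\omega)-\phi^0_\Lambda(e\in\omega)~\leq~\eps_\ell.\qedhere
\]
\end{proof}

We now turn to the spins given the environment. The next lemma is deterministic.

\begin{lemma}\label{lem:local}
Let $(A,W)$ be either $(\cP_s,\Lambda_{s+\ell})$ with $s+4\ell\leq N/4$, or $(\cP,\T)$. Let $b$ be the number of bad vertices in $W$. Then
$$\cG_A(\omega)~\subseteq~\sum_{x\in W}\cG_{B_x}(\omega)+\mathcal K$$
for some group $\mathcal K$ of spin configurations with at most $Cb$ generators.
\end{lemma}

\begin{proof}
For each good vertex $v$, choose a lattice path $\gamma_v$ in $\Lambda_\ell(v)$ from $v$ to its main cluster. Take it empty if $v$ is in that cluster.

Let $e=uv$ have two good endpoints. The far ends of $\gamma_u$ and $\gamma_v$ are joined by an open path $\gamma_e$ in $\Lambda_{\ell+1}(u)$. By \eqref{eq:fill} there is $k_e\subseteq\cP_{\ell+1}(u)$ with
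$$\partial k_e~=~e+\gamma_u+\gamma_v+\gamma_e.$$
If $e$ is open and $u,v$ lie in their main clusters, we choose $\gamma_e=e$ and $k_e=\emptyset$. If $e$ has a bad endpoint, we put $k_e=\emptyset$.

For a plaquette $P$, set $z_P:=P+\sum_{e\in\partial P}k_e$. If all four corners of $P$ are good, each $\gamma_v$ appears twice in $\partial z_P$, so $\partial z_P=\sum_{e\in\partial P}\gamma_e\subseteq\omega$. In that case $z_P\in\cG_{B_x}(\omega)$ for any corner $x$. Let $\mathcal K$ be generated by the $z_P$ for which $P$ has all its corners in $W$ and at least one of them is bad.

Take $a\in\cG_A(\omega)$. If a connected component of $\partial a$ lies in $\Lambda_\ell(x)$ for one of its vertices $x$, remove it by adding an element of $\cG_{B_x}(\omega)$ supported in $\cP_\ell(x)$, using \eqref{eq:fill}. Removing all such components gives a configuration $a'$ whose plaquettes have all their corners in $W$. Each vertex of $\partial a'$ is joined by an open path to distance $\ell$ from itself, so it is bad or lies in its main cluster. Thus $k_e=\emptyset$ for all $e\in\partial a'$, and
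\[
\sum_{P\in a'}z_P~=~a'+\sum_{e\in\partial a'}k_e~=~a'.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:fact}
If $r\geq1$ and $r+8\ell\leq N/4$, then
\begin{equation}\label{eq:fact}
\Ent_{\cP_r}f~\leq~C\sum_{x\in\Lambda_{r+5\ell}}\big(\Ent_{B_x}f+\eps_\ell\big).
\end{equation}
The same bound holds for $\Ent f$, with the sum taken over $x\in\T$.
\end{proposition}

\begin{proof}
Let $I=E_r$, $A=\cP_{r+4\ell}$ and $Y=a_{A^c}$. The spins outside $\cP_r$ determine the flux outside $I$. Given these spins, $\omega_{I^c}$ is therefore independent of $a_{\cP_r}$, and the chain rule gives
\begin{align}
\Ent_{\cP_r}f~&=~D(a_{\cP_r},\omega_I\,|\,a_{\cP_r^c},\omega_{I^c})~\leq~D(a_A,\omega_I\,|\,Y,\omega_{I^c})\notag\\
&=~D(a_A\,|\,Y,\omega)+D(\omega_I\,|\,Y,\omega_{I^c}).\label{eq:split}
\end{align}
Let $b$ be the number of bad vertices in $\Lambda_{r+5\ell}$. By \eqref{eq:bad}, $\tilde\mu[b]$ is bounded by the right side of \eqref{eq:fact}.

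\smallskip\noindent\textbf{The spins.}
For a law $\lambda$ on spin configurations and a subgroup $G$ with uniform measure $u_G$, put $\sD_G(\lambda)=D(\lambda\|\lambda*u_G)$. This is the increase in Shannon entropy caused by adding an independent uniform element of $G$. It increases with $G$ and is at most $\log|G|$. By data processing,
$$\sD_{G+G'}(\lambda)~=~\sD_G(\lambda)+\sD_{G'}(\lambda*u_G)~\leq~\sD_G(\lambda)+\sD_{G'}(\lambda).$$
For any set $A'$ of plaquettes, $D(a_{A'}\,|\,a_{A'^c},\omega)$ is the mean of $\sD_{\cG_{A'}(\omega)}(\tilde\mu(\cdot\,|\,\omega))$. It is also at most $D(a_{A'},\omega\,|\,a_{A'^c})=\Ent_{A'}f$. So Lemma~\ref{lem:local} yields
$$D(a_A\,|\,Y,\omega)~\leq~\sum_{x\in\Lambda_{r+5\ell}}\Ent_{B_x}f+C\tilde\mu[b].$$

\smallskip\noindent\textbf{The environment.}
By Bayes' rule,
\begin{equation}\label{eq:bayes}
D(\omega_I\,|\,Y,\omega_{I^c})~=~\tilde\mu\Big[\log\frac{\tilde\mu(\omega_I\,|\,Y,\omega_{I^c})}{\phi(\omega_I\,|\,\omega_{I^c})}\Big]+\tilde\mu\Big[\log\frac{\nu(Y\,|\,\omega_{I^c})}{\nu(Y\,|\,\omega)}\Big].
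\end{equation}
For the first term, reveal the edges of $I$ one at a time and apply Lemma~\ref{lem:edge}. This is allowed because $B_x\subseteq A$ for $x\in\Lambda_r$. The result is bounded by the right side of \eqref{eq:fact}.

For the second term, let $m(\omega)$ be the number of distinct restrictions to $A^c$ of elements of $\cG(\omega)$. It increases with $\omega$, and $\nu(Y\,|\,\omega)$ is either $0$ or $1/m(\omega)$. The ratio inside the logarithm is therefore at most $m(\omega\cup I)/m(\omega\setminus I)$. Let $\eta=\omega\cap(E_{r+4\ell}\setminus I)$. Let $J$ be the number of \emph{crossing} clusters of $\eta$, meaning those that meet both $\Lambda_r$ and $\Gamma_{r+4\ell}$. We claim that
\begin{equation}\label{eq:index}
\frac{m(\omega\cup I)}{m(\omega\setminus I)}~\leq~2^{(J-1)^+}\qquad\text{and}\qquad J~\leq~1+(2d+1)b.
\end{equation}

For $a\in\cG(\omega\cup I)$, let $\Sigma$ be the set of odd vertices of $\partial a\cap I$. As $\partial a$ is even, each non-crossing cluster of $\eta$ (isolated vertices included) contains an even number of vertices of $\Sigma$. The parities in the $J$ crossing clusters are linear in $a$ and sum to zero. Hence they all vanish on a subgroup of index at most $2^{(J-1)^+}$. For $a$ in this subgroup there is $\zeta\subseteq\eta$ whose set of odd vertices is $\Sigma$. By \eqref{eq:fill}, $(\partial a\cap I)+\zeta=\partial a'$ for some $a'\subseteq A$. Then $a+a'$ lies in $\cG(\omega\setminus I)$ and agrees with $a$ on $A^c$. This proves the first bound.

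Each crossing cluster contains a vertex of the connected graph $\Gamma_{r+2\ell}$. If that vertex is good, the crossing cluster contains its main cluster. Deleting the bad vertices from $\Gamma_{r+2\ell}$ leaves at most $1+2db$ components, and the main clusters along one component all lie in a single cluster of $\eta$. At most $b$ further crossing clusters pass through bad vertices. This proves \eqref{eq:index}.

The second term of \eqref{eq:bayes} is thus at most $C\tilde\mu[b]$, and \eqref{eq:fact} follows from \eqref{eq:split}. For the whole torus take $I=E$ and $A=\cP$. Then $Y$ is trivial, the second term of \eqref{eq:bayes} vanishes, and the rest of the argument is unchanged.
\end{proof}

\subsection{From blocks to single plaquettes}\label{subsec:single}

\begin{lemma}\label{lem:poincare}
For all large $r$, all $N\geq r^{10}$ and every function $u$,
\begin{equation}\label{eq:poincare}
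\Var_{\cP_r}u~\leq~r^C\sum_{P\in\cP_{r^9}}\Var_Pu+\eps_r\|u\|_2^2.
\end{equation}
Moreover, for every density $f$,
\begin{equation}\label{eq:L1}
\|f-\sE_{\cP_r}f\|_1~\leq~r^C\max_P\|f-\sE_Pf\|_1+\eps_r.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:fact} to $u^2/\|u\|_2^2$ and use \eqref{eq:entvar}. For $u\geq0$, $\ell\geq3$ and $6\ell^2\leq N/4$, we obtain
\begin{equation}\label{eq:L2}
\Var_{\cP_{3\ell^2}(x)}u~\leq~C\ell^d\sum_{y\in\Lambda_{6\ell^2}(x)}\Var_{\cP_{3\ell}(y)}u+\eps_\ell\|u\|_2^2.
\end{equation}
This extends to signed $u$, since the positive and negative parts satisfy
$$\tfrac12\Var_Au~\leq~\Var_Au_++\Var_Au_-~\leq~\Var_Au.$$
All blocks in \eqref{eq:L2} lie in $A'=\cP_{3\ell^4}(x)$. Replacing $u$ by $u-\sE_{A'}u$ changes none of their variances, so we may replace $\|u\|_2^2$ by $\Var_{A'}u$. This allows the error to be absorbed at the next scale.

Let $\ell_{k+1}=\ell_k^2$, where $\ell_0$ is a large constant. Given $r>\ell_0$, let $n$ be minimal with $\ell_{n-1}\geq r$, so that $\ell_n\leq r^4$. Define
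$$\cV_k~:=~\sum_{x\in\T}e^{-\dist(x,o)/\ell_n}\Var_{\cP_{3\ell_k}(x)}u,\qquad0\leq k\leq n+1.$$
The weights change by a factor of at most $e^6$ over distance $6\ell_n$. Summing \eqref{eq:L2}, we find a constant $C_1$, independent of $\ell_0$, such that
$$\cV_{k+1}~\leq~\ell_k^{C_1}\cV_k+\delta_k\cV_{k+2},\qquad\delta_k:=C_1e^{-\ell_k/C_1},\qquad0\leq k\leq n-1.$$
Choose $\ell_0$ so that $4\delta_k\ell_k^{2C_1}\leq1$ for all $k$. Put $\delta:=\delta_{n-1}\cV_{n+1}$, and note that $\delta\leq\eps_r\|u\|_2^2$. We claim that
\begin{equation}\label{eq:down}
\cV_{k+1}~\leq~2\ell_k^{C_1}\cV_k+\delta,\qquad0\leq k\leq n-1.
\end{equation}
This is clear for $k=n-1$. If it holds for $k+1$, then
$$\cV_{k+1}~\leq~\ell_k^{C_1}\cV_k+\delta_k\big(2\ell_k^{2C_1}\cV_{k+1}+\delta\big)~\leq~\ell_k^{C_1}\cV_k+\tfrac12\cV_{k+1}+\tfrac12\delta,$$
so it holds for $k$.

Since $\ell_0\ell_1\cdots\ell_{n-1}\leq\ell_n$, iterating \eqref{eq:down} gives
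$$\Var_{\cP_r}u~\leq~\cV_n~\leq~r^C(\cV_0+\delta).$$
The terms of $\cV_0$ with $\dist(x,o)>\ell_n^2$ contribute at most $\eps_r\|u\|_2^2$. The other terms involve blocks of bounded size inside $\cP_{r^9}$. On such a block the variance is at most $C$ times the sum of the single-plaquette variances, because all conditional probabilities are bounded below. This proves \eqref{eq:poincare}.

For \eqref{eq:L1}, let $a\sim\pi$, and let $a'$ be obtained from $a$ by resampling a set $A$. Then
$$\int_0^\infty\Var_A\mathbf 1\{f>s\}\,ds~=~\tfrac12\mathbb E|f(a)-f(a')|,$$
which lies between $\frac12\|f-\sE_Af\|_1$ and $\|f-\sE_Af\|_1$. Apply \eqref{eq:poincare} to $\mathbf 1\{f>s\}$ and integrate over $s$.
\end{proof}

Let $\ell$ be large, put $w=\ell^{10}$ and $A_j=\cP_{jw}$, and note that $5\ell+(3\ell)^9\leq w$. We combine Proposition~\ref{prop:fact} with \eqref{eq:entvar} and with \eqref{eq:poincare} at radius $3\ell$. There is a constant $C_0$ such that, with $M:=\ell^{C_0}$, every density satisfies
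\begin{align}
\Ent_{A_j}f~&\leq~M\sum_{P\in A_{j+1}}\Ent_Pf+(jw)^d\eps_\ell,\label{eq:locAT}\\
\Ent f~&\leq~M\sum_{P\in\cP}\Ent_Pf+N^d\eps_\ell.\label{eq:globAT}
\end{align}
Here we require $N\geq(3\ell)^{10}$, and in \eqref{eq:locAT} also $N\geq4(j+1)w$.

\subsection{Forgetting and persistence}\label{subsec:weights}

The two parts of the next lemma play the roles of conditions (A2) and (A3) for good boxes in \cite{SV}. Neither makes any assumption on the state far from $o$.

\begin{lemma}\label{lem:forget}
There is an integer $C_2$ such that the following holds for all large $\ell$, with $L=\ell^{C_2}$ and $N\geq4L$. Let $P$ be a plaquette containing $o$, let $f$ be a density and let $t\geq0$ be an integer. Then
$$\|f_t-\sE_Pf_t\|_1~\leq~\eps_\ell$$
in each of the following cases:
\begin{itemize}
\item[(a)] $t\geq L$;
\item[(b)] $f=\sE_{\cP_L}f$.
\end{itemize}
\end{lemma}

\begin{proof}
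Write $F_j(t)=\Ent_{A_j}f_t$. We use the following claim, which is proved afterwards.

\begin{claim}\label{cl:balance}
If $0\leq t\leq t'\leq t+1$ and $N\geq4(j+1)w$, then
$$F_j(t')+\int_t^{t'}\sum_{P\in A_j}\Ent_Pf_s\,ds~\leq~F_{j+1}(t)+(jw)^{2d}\eps_\ell.$$
\end{claim}

Let $s\in[t,t+1]$. By the claim on $[s,t+1]$ and by \eqref{eq:locAT},
$$F_j(t+1)~\leq~F_{j+1}(s)+(jw)^{2d}\eps_\ell~\leq~M\sum_{P\in A_{j+2}}\Ent_Pf_s+(jw)^{2d}\eps_\ell.$$
Insert this into the claim for $j+2$ on $[t,t+1]$, and use $F_j\leq F_{j+2}$. This gives
$$(1+1/M)\,F_j(t+1)~\leq~F_{j+3}(t)+(jw)^{2d}\eps_\ell.$$

Let $\theta=1/(8M)$ and $R=\lceil\ell/\theta\rceil$, and define the weighted entropy
$$\Psi(t)~:=~\sum_{j=1}^Re^{-\theta j}F_j(t).$$
Both $R$ and $w$ are polynomial in $\ell$. We choose $C_2$ so that $L\geq(R+3)w+(3\ell)^{10}$. Since $F_j\leq C(jw)^d$ and $e^{-\theta R}\leq e^{-\ell}$, the three terms with index above $R$ contribute only $\eps_\ell$ to the weighted sum. Hence
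$$\Psi(t+1)~\leq~\frac{e^{3\theta}}{1+1/M}\Psi(t)+\eps_\ell~\leq~e^{-\theta}\Psi(t)+\eps_\ell.$$
Iterating, $\Psi(t)\leq e^{-\theta t}\Psi(0)+\eps_\ell$ for all integers $t\geq0$.

In case (a) we have $\Psi(0)\leq\ell^C$ and $\theta t\geq\ell$. In case (b) we have $\Psi(0)=0$. In both cases $\Ent_Pf_t\leq F_1(t)\leq\eps_\ell$, and Pinsker's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Claim \ref{cl:balance}]
Call two plaquettes adjacent if they share an edge. For a set $A$, a plaquette $P$ and a density $g$, we have three rules.
\begin{itemize}
\item If $P\in A$, the chain rule gives $\Ent_A\sE_Pg=\Ent_Ag-\Ent_Pg$.
\item If $P$ is neither in $A$ nor adjacent to $A$, then $\sE_P$ and $\sE_A$ commute. By data processing, $\Ent_A\sE_Pg\leq\Ent_Ag$.
\item In all cases, $\Ent_A\sE_Pg\leq\Ent_{A\cup P}\sE_Pg\leq\Ent_{A\cup P}g$.
\end{itemize}

Let $P_1,\ldots,P_n$ be the plaquettes that ring in $(t,t']$, in order. Put $g_0=f_t$ and $g_i=\sE_{P_i}g_{i-1}$. Going backwards from $A^{(n)}=A_j$, let $A^{(i-1)}=A^{(i)}\cup P_i$ if $P_i$ is adjacent to $A^{(i)}$, and $A^{(i-1)}=A^{(i)}$ otherwise. The three rules give
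\begin{equation}\label{eq:quenched}
\Ent_{A_j}g_n+\sum_{i:P_i\in A_j}\Ent_{P_i}g_{i-1}~\leq~\Ent_{A^{(0)}}f_t.
\end{equation}
Given the clocks, the density at time $s$ is one of the $g_i$, and its average over the clocks is $f_s$. By convexity, the mean of the left side of \eqref{eq:quenched} is thus at least the left side of the claim.

If $A^{(0)}\subseteq A_{j+1}$, the right side of \eqref{eq:quenched} is at most $F_{j+1}(t)$. Otherwise there is a path of $w$ adjacent plaquettes, starting next to $A_j$, which ring at decreasing times. This has probability at most $|A_j|C^w/w!$. On that event we bound the left side of \eqref{eq:quenched} by $C(|A_j|+n_j)$, where $n_j$ is the number of rings in $A_j$. The Cauchy--Schwarz inequality gives the stated error.
\end{proof}

\subsection{Renormalization in time}\label{subsec:renorm}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Define
$$\Delta(t)~:=~\sup_f\max_P\|f_t-\sE_Pf_t\|_1,$$
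where the supremum is over all densities. This is nonincreasing in $t$ and at most $2$.

Fix $f$, an integer $t$, and a plaquette $P$ with a corner $o$. Let $L=\ell^{C_2}$, assume $N\geq L^{10}$, and put $g=\sE_{\cP_L}f_t$. By \eqref{eq:L1},
$$\|f_t-g\|_1~\leq~L^C\Delta(t)+\eps_\ell.$$
Write $f_t=g+\frac12\|f_t-g\|_1(h^+-h^-)$ with densities $h^\pm$, and run the dynamics for a further time $t$. Lemma~\ref{lem:forget}(b) applies to $g$, and the definition of $\Delta(t)$ applies to $h^\pm$. Thus
$$\|f_{2t}-\sE_Pf_{2t}\|_1~\leq~\eps_\ell+\|f_t-g\|_1\,\Delta(t).$$
Consequently there is a constant $K$ such that
\begin{equation}\label{eq:double}
\Delta(2t)~\leq~\ell^K\Delta(t)^2+Ke^{-\ell/K}\qquad\text{whenever }\ell\geq K\text{ and }N\geq\ell^K.
\end{equation}

Set $m_k=2^km_0$ and $b_k=2^{-K-1}m_k^{-K}e^{-m_k/(4K)}$. Then $m_k^Kb_k^2=b_{k+1}/2$. Fix an integer $m_0\geq K$ so large that $Ke^{-m_k/K}\leq b_{k+1}/2$ for all $k$. By Lemma~\ref{lem:forget}(a) with a large fixed $\ell$, there are integers $t_0$ and $N_0$ such that $\Delta(t_0)\leq b_0$ for all $N\geq N_0$. Induction with \eqref{eq:double} at $\ell=m_k$ gives $\Delta(2^kt_0)\leq b_k$ as long as $m_k^K\leq N$. By monotonicity,
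$$\Delta(t)~\leq~Ce^{-ct},\qquad t\leq N^c.$$

Finally, $\Ent_Pf\leq C\Var_P\sqrt f\leq C\|f-\sE_Pf\|_1$. For large $t\leq N^c$, we apply \eqref{eq:globAT} with $\ell=\lfloor t\rfloor$, after decreasing $c$ if necessary. This gives
$$\Ent f_t~\leq~CN^d\big(t^{C_0}\Delta(t)+\eps_{\lfloor t\rfloor}\big)~\leq~CN^de^{-ct}.$$
For bounded $t$ the proposition follows from $\Ent f_t\leq CN^d$.
\end{proof}

\section{Lower bounds on the mixing time}\label{sec:lower}

The first bound is a version of the argument of Hayes and Sinclair \cite{HS}, shortened by gauge invariance.

\begin{lemma}\label{lem:log}
For every $\beta>0$ and $\kappa\in(0,1/2)$, we have $t_\mix(\kappa)\geq\frac d4\log N$ for large $N$.
\end{lemma}

\begin{proof}
Let $\chi_P=\pm1$ be the spin at $P$. Adding the six faces of a three-dimensional unit cube preserves $\pi$. For $P\neq Q$, some such cube has $P$ as a face but not $Q$. So the $\chi_P$ are centred and orthonormal under $\pi$.

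The Dirichlet form of $\chi_P$ is at most $1$. By the spectral theorem and Jensen's inequality, $\pi[\chi_Pe^{t\mathcal L}\chi_P]\geq e^{-t}$. Let $t=\frac d4\log N$. Summing over $P$, we find $a$ such that the function $W=\sum_P\chi_P(a)\chi_P$ satisfies $\mu_a^t[W]\geq|\cP|N^{-d/4}$.

Start the dynamics from $a$, and count paths of rings as in Claim~\ref{cl:balance}. Except with probability $N^{-10d}$, the spin at $P$ at time $t$ equals a function of the updates within distance $\log^2N$ of $P$. Hence $W$ has variance at most $|\cP|\log^CN$ under $\mu^t_a$. Under $\pi$ it has mean $0$ and variance $|\cP|$. By Chebyshev's inequality, $\|\mu_a^t-\pi\|_\TV\to1$.
\end{proof}

\begin{lemma}\label{lem:exp}
For every $\beta>\beta_c$ and $\kappa\in(0,1/2)$, we have $t_\mix(\kappa)\geq e^{cN}$ for large $N$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of $a$ for which every component of $\partial a$ has diameter less than $N/10$. Since $\partial a\subseteq\omega$, properties (C) and (F4) give $\pi(\Omega^c)\leq Ce^{-cN}$.

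For each possible component $Z$, use \eqref{eq:fill} to fix $b_Z$ with $\partial b_Z=Z$, supported within distance $N/10$ of a vertex of $Z$. For $a\in\Omega$, the configuration $\hat a=a+\sum_Zb_Z$ has no flux, where the sum is over the components of $\partial a$. It therefore has a class in $H_2(\T;\Z_2)$.

Suppose that $a$ and $a'=a+P$ both lie in $\Omega$. Their flux components differ only among those touching $P$. So $\hat a+\hat a'$ is a $2$-cycle in a box of radius $N/5+1$, and the two classes agree. Thus the class can only change by way of a visit to $\Omega^c$.

Adding a coordinate $2$-torus preserves the flux, and hence $\pi$, and it shifts the class. All $2^{\binom d2}\geq8$ classes therefore have the same mass. Let $\Omega_0\subseteq\Omega$ be one of them, so that $c\leq\pi(\Omega_0)\leq1/8$. Started from $\pi(\cdot\,|\,\Omega_0)$, the chain enters $\Omega^c$ by time $t$ with probability at most $t|\cP|\pi(\Omega^c)/\pi(\Omega_0)$. This tends to $0$ for $t=e^{c'N}$ with $c'$ small. At that time the distance from $\pi$ is at least $7/8-o(1)$.
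\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BCPSV} A.~Blanca, P.~Caputo, D.~Parisi, A.~Sinclair and E.~Vigoda. Entropy decay in the Swendsen--Wang dynamics on $\Z^d$. \emph{Ann. Appl. Probab.} 32, 2022.
\bibitem{BGPZ} A.~Blanca, R.~Gheissari, H.~Park and X.~Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059, 2026.
\bibitem{Bod} T.~Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6, 1996.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DGR} H.~Duminil-Copin, S.~Goswami and A.~Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020.
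\bibitem{DRT} H.~Duminil-Copin, A.~Raoufi and V.~Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.
\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem{GJ} G.~Grimmett and S.~Janson. Random even graphs. \emph{Electron. J. Combin.} 16, 2009.
\bibitem{HK} U.~T.~Hansen and F.~R.~Klausen. The supercritical loop $O(1)$ and random current models: uniqueness and mixing. arXiv:2603.28520, 2026.
\bibitem{HS} T.~Hayes and A.~Sinclair. A general lower bound for mixing of single-site dynamics on graphs. \emph{Ann. Appl. Probab.} 17, 2007.
\bibitem{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{Mal} A.~Malacan. Slow and rapid mixing in $\Z_2$ hyperlattice gauge theory. arXiv:2611.19051, 2026.
\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 1994.
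\bibitem{Pis} A.~Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{SPKL} C.~Stahl, B.~Placke, V.~Khemani and Y.~Li. Slow mixing and emergent one-form symmetries in three-dimensional $\Z_2$ gauge theory. arXiv:2601.06010, 2026.
\bibitem{SV} A.~Stauffer and O.~Vavtar. Mixing times of spin systems on dynamical percolation. arXiv:2607.02477, 2026.
\bibitem{Weg} F.~Wegner. Duality in generalized Ising models and phase transitions without local order parameters. \emph{J. Math. Phys.} 12, 1971.
\end{thebibliography}

\appendix
\section{An upper bound at all temperatures}\label{app:paths}

We unwind the flux one loop at a time, as Jerrum and Sinclair \cite{JS} do for even subgraphs. The open ends are closed up by strings of length $O(N)$.

\begin{lemma}\label{lem:paths}
For every $\beta>0$ and $\kappa\in(0,1/2)$, we have $t_\mix(\kappa)\leq e^{CN}$ for large $N$.
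\end{lemma}

\begin{proof}
We first construct, for each $z\subseteq\cP$, a sequence $\emptyset=z_0,z_1,\ldots,z_n=z$ with $n\leq N^C$, in which consecutive terms differ by one plaquette and
\begin{equation}\label{eq:barrier}
|\partial z_i\setminus\partial z|~\leq~CN\qquad\text{for all }i.
\end{equation}

For each vertex $v$, fix a path $\gamma_v$ of length at most $dN$ from $o$ to $v$. For $e=uv$, consider the closed walk formed by $\gamma_u$, $e$ and $\gamma_v$. Sort its steps by coordinate direction, using $O(N^2)$ swaps of consecutive steps in different directions. Each swap adds the flux of one plaquette and preserves the length of the walk. Modulo $2$, the sorted walk is a sum $\lambda_e$ of coordinate circles through $o$. We obtain a list of plaquettes whose sum $k_e$ satisfies
$$\partial k_e~=~e+\gamma_u+\gamma_v+\lambda_e,$$
and all of whose partial sums have flux of size at most $CN$.

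Decompose $\partial z$ into closed trails and list its edges trail by trail. Every initial segment $\sigma$ then has at most two odd vertices. Flip the lists for these edges in order. After the segment $\sigma$, the flux is $\sigma$ plus at most two paths $\gamma_v$ and at most $d$ coordinate circles. So \eqref{eq:barrier} holds throughout this stage.

At the end, the flux is $\partial z+\sum_e\lambda_e$. A nonzero sum of coordinate circles through $o$ is not a flux, so $\sum_e\lambda_e=\emptyset$. Hence $z+\sum_ek_e$ is a $2$-cycle, which is a sum of coordinate $2$-tori and of boundaries of unit cubes. Flip these one after another, sweeping each torus row by row. This never creates more than $CN$ additional flux, and the sequence ends at $z$.

Now let $a$ be any configuration. Each edge of $\partial z$ lies in exactly one of $\partial a$ and $\partial(a+z)$, and this remains true when $a$ is replaced by $a+z_i$. That replacement does not affect edges outside $\partial z\cup\partial z_i$. By \eqref{eq:barrier},
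$$\pi(a)\pi(a+z)~\leq~e^{CN}\pi(a+z_i)\pi(a+z_i+z).$$
Use the Cauchy--Schwarz inequality along the path $(a+z_i)_i$ and substitute $b=a+z_i$. For any function $u$ this gives
\begin{align*}
\Var_\cP u~&=~\frac12\sum_{a,z}\pi(a)\pi(a+z)\big(u(a)-u(a+z)\big)^2\\
&\leq~N^{2C}e^{CN}\sum_{b,z}\pi(b)\pi(b+z)\sum_P\big(u(b)-u(b+P)\big)^2~\leq~e^{C'N}\sum_P\Var_Pu,
\end{align*}
since $\sum_z\pi(b+z)=1$. The spectral gap is thus at least $e^{-C'N}$. As $\min_a\pi(a)\geq e^{-CN^d}$, the lemma follows.
\end{proof}

\end{document}
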